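\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lemma}[theor]{Lemma}
\newcommand{\bT}{\mathbb T}
\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\EE}{\mathbf E}
\newcommand{\mm}{\mathbf m}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cC}{\mathcal C}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{The Complemented Subspaces of $H^\infty$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every infinite dimensional complemented subspace of $H^\infty(\bT)$ is isomorphic to $\ell^\infty$ or to $H^\infty(\bT)$.

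No weak$^*$ continuity of the projection is assumed. The result contains J.~Bourgain's theorem that $H^\infty$ is primary.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $X$ be an infinite dimensional complemented subspace of $H^\infty=H^\infty(\bT)$. There are two classical examples: $H^\infty$ itself, and $\ell^\infty$, which comes from interpolating sequences. J.~Lindenstrauss \cite{li} showed that $\ell^\infty$ is prime. P.~Wojtaszczyk \cite{wo} showed that $H^\infty$ is isomorphic to $\ell^\infty(H^\infty)$, and J.~Bourgain \cite{b1} that $H^\infty$ is primary. W.~Lusky \cite{lu} found that the radially weighted $H^\infty$ spaces fall into exactly two isomorphism classes, those of $\ell^\infty$ and $H^\infty$. We prove the same alternative for all complemented subspaces.

\begin{theor}\label{main}
An infinite dimensional complemented subspace of $H^\infty$ is isomorphic to $\ell^\infty$ or to $H^\infty$.
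\end{theor}

Since $H^\infty$ is not isomorphic to $\ell^\infty$, this implies Bourgain's theorem. By duality, a complemented subspace of $L^1/H^1_0$ either is an $\mathcal L_1$ space or has dual isomorphic to $H^\infty$.

The method of \cite{b1} factors the identity through $T$ or $\Id-T$ for an arbitrary operator $T$. H.~M.~Wark \cite{wa} and P.~F.~X.~M\"uller \cite{mu1} carried it over to $\ell^\infty(H^p)$, $1\le p<\infty$. For later work see \cite{lmms,ac}. Such results identify one summand of a decomposition. To identify both we have to use the equation $P^2=P$.

We do this by letting $P^*$ act on analytic martingales whose distributions become more and more singular. Along almost every path, the image becomes singular at some relative speed $\rho\in[0,1]$. The proof has three parts.
\begin{enumerate}
\item If $X$ is not injective, then $P$ has a nontrivial part of positive speed. Speeds multiply under composition, so $P$ weighted by $\rho^n$ is again an idempotent. Hence a fixed portion of $P$ has speed arbitrarily close to $1$. This is Section~4.
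\item That portion of $P$ almost intertwines multiplication by an inner function with multiplication by a unimodular function. This is Section~5.
\item Such a relation forces the identity of $H^\infty$ to factor through $P$. This is Section~3.
\end{enumerate}

We work in the Brownian model of $H^\infty$ due to N.~Varopoulos \cite{va}. The first part was suggested by the proof of Cohen's idempotent theorem through powers of generalized characters, see \cite{hmp}. Lemmas~\ref{clock} and~\ref{cut} are variants of the analytic majorants and cut-off functions of Bourgain \cite{b2} and S.~V.~Kislyakov \cite{ki}. Lemma~\ref{gw} is a quantitative form of an argument of A.~Gleason and H.~Whitney \cite{gw}.

\section{Notation and Preliminaries}

Most objects below come in sequences. We suppress the index and take limits along a free ultrafilter. The symbol $o(\cdot)$ refers to this limit, and constants $C$ do not depend on the index.

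\paragraph{Holomorphic Martingales.}
Let $(\Omega,\cF_t,\bP)$ be the Wiener space of planar Brownian motion $Z$. Write $\bE_t$ and $\bP_t$ for conditioning on $\cF_t$. A martingale has the form
$$M=M_0+\int\partial M\,dZ+\int\bar\partial M\,d\bar Z .$$
It is holomorphic if $\bar\partial M=0$ and antiholomorphic if $\partial M=0$. Its maximal function and quadratic variation are $M^*$ and $\la M\ra$. We use the following facts on the holomorphic spaces $H^q(\Omega)$, see \cite{va} and \cite[Chapter 1]{mu2}.
\begin{itemize}
\item The maps $\bE_t$ are multiplicative, $\|M^*\|_q\le C_q\|M\|_q$ for all $q>0$, and outer functions exist.
\item The Hilbert transform $\cH$ is bounded on $L^q$, $1<q<\infty$, and $H^\infty(\Omega)$ is the annihilator of $H^1_0(\Omega)$.
\item $H^q(\bT)$ is $1$-complemented in $H^q(\Omega)$ for $q\ge1$, by a conditional expectation.
\end{itemize}
The space $\mathcal M^1$ of all martingales with $M^*\in L^1$ has dual $\mathrm{BMO}$. It has the bounded approximation property. (Average the integrands over the intervals of a grid and condition on the discretized earlier increments. These operators are uniformly bounded by L\'epingle's inequality.)

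\paragraph{The Projection.}
We need two copies of Wiener space. The first, $\Omega$, carries a parameter $z$ and the time $t$. The second, $(\Omega',\cF'_r,\bP')$, carries the algebra
$$A=H^\infty(\Omega')\subset L^\infty(\Omega')=C(K).$$
We regard $X$ as the range of a projection $P$ on $A$, and we extend $P$ to an operator $\bar P$ on the injective space $C(K)$. Put $\nu_x=\bar P^*\delta_x$ and $\bar\nu_x=|\bar P|^*\delta_x$, where $|\bar P|$ is the modulus of $\bar P$. Then $|\nu_x|\le\bar\nu_x$, and both kernels are weak$^*$ continuous in $x\in K$. Square brackets denote classes modulo $A^\perp$.

\paragraph{Kernels and Test Martingales.}
A kernel is a product $k=\kappa w$, where $w$ is a positive measure on $K$ and $\kappa\in L^1(w;L^2(\Omega))$. A continuous map $\Psi:K\to L^2(\Omega)$ is $A$-valued if $\bE(\xi\Psi)\in A$ for all $\xi\in L^2(\Omega)$. In that case $\la k,\Psi\ra=\int\bE(\kappa\Psi)\,dw$ depends only on $F=[k]$. We call $\Psi$ a \emph{test martingale} if, in addition,
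$$\|\Psi\|=\sup_x\|\Psi(x)\|_{\mathrm{BMO}}<\infty .$$
For $F$ of mean zero put
$$\|F\|_1=\inf\int\bE|\kappa|\,dw,\qquad \|F\|_\wedge=\inf\int\bE\kappa^*\,dw ,$$
with infima over the kernels representing $F$. By the approximation property, $\|F\|_\wedge$ is equivalent to the norm of $\mathcal M^1\hat\otimes A^*$, and
\begin{equation}\label{dual}
\|F\|_\wedge\sim\sup\{|\la F,\Psi\ra|:\|\Psi\|\le1\}.
\end{equation}
The pairing is bilinear, so holomorphic $F$ annihilate holomorphic $\Psi$.

\paragraph{Absolutely Continuous Models.}
The next lemma takes the place of weak$^*$ continuity of $P$.

\begin{lemma}\label{transfer}
Let $w\ge0$ be a measure on $K$ and $\e>0$. Let finitely many Banach spaces $E_k$ and elements $\phi_k\in E_k\otimes C(K)$ be given. Each weak$^*$ neighbourhood of $w$ contains a strictly positive $w'\in L^1(\Omega')$ with
$$\|[\phi_kw']\|_{E_k\hat\otimes L^1/H^1_0}\le\|[\phi_kw]\|_{E_k\hat\otimes A^*}+\e .$$
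\end{lemma}

\begin{proof}
We may take $E_k$ finite dimensional. Then $v\mapsto[\phi_kv]$ on $C(K)^*$ is the second adjoint of the same map on $L^1$. Goldstine's theorem, for an equivalent norm, gives $v\in L^1$ near $w$ which satisfies the required bounds and $\|v\|\le\|w\|$. Since $\bE'v$ is close to $\|w\|$, the function $v$ is close to $|v|$ in norm.
\end{proof}

\paragraph{Clocks.}

\begin{lemma}\label{clock}
Let $g:K\to L^1_+(\Omega)$ be locally constant with $\bE g\le1$, and let $\Psi$ be a test martingale with $\|\Psi\|\le1$. There is a test martingale $\lambda$, with real part $\Lambda\ge\log(1+g)$, such that for all $x$, $t$ and $0<\alpha<1$,
\begin{gather}
|\Im\lambda|\le C,\qquad \bE e^{\Lambda}\le C,\qquad \bE_te^{\alpha\Lambda}\le C_\alpha e^{\alpha\Lambda},\label{cl1}\\
|\Psi-\Psi_t|\le C(\Lambda-\Lambda_t+C).\label{cl2}
\end{gather}
\end{lemma}

\begin{proof}
Fix a probability density $w\ge1/2$ on $\Omega'$. Consider the sublinear operators
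$$|\cH R|,\qquad \sup_t(\bE_tR^{q})^{1/q}\quad(q=2-2^{-k},\ k\ge0),\qquad \sup_te^{\gamma|\Psi-\Psi_t|}\bE_tR,$$
where $\cH$ acts in $x$. They are bounded on $L^2(\Omega\times\Omega')$. For the last one take $\gamma$ small and use the John--Nirenberg inequality together with the weighted Doob inequality \cite{ik}. Let $T$ be a norm convergent positive combination of all of them. Rubio de Francia's series
$$R=\sum_{j\ge0}(2\|T\|)^{-j}\,T^j\sqrt{(1+g)w}$$
satisfies $\|R\|_2\le C$ and $TR\le CR$. In the same way find $R_0\ge(\bE R^2)^{1/2}$ on $\Omega'$ with $\|R_0\|_2\le C$ and $|\cH R_0|\le CR_0$. Put
$$O=R+i\cH R,\qquad O_0=R_0+i\cH R_0,\qquad\lambda=2\log O-2\log O_0 .$$
Then $\lambda$ is holomorphic in $x$ and satisfies \eqref{cl1} and \eqref{cl2}. Moreover $\log(1+g)-\Lambda\le d_0$, where $d_0=\log(|O_0|^2/w)$ and $\bE'(e^{d_0}w)\le C$.

To obtain continuity in $x$ we need some compactness. Call a bounded family in $L^2(\Omega';L^2(\Omega))$ thin if, for each $\e>0$, it lies within $\e$ of $L^2(\Omega';E)$ for some finite dimensional $E$. The operator $\cH$ preserves thin families. So do the modulus and the maximal operators: they act on each fibre, are homogeneous and Lipschitz, and map compact sets into compact sets independent of $x$. Thus the functions $O$ form a thin family as $w$ varies. Where $d_0\le s$ we have $\Re O/|O_0|\ge e^{-s/2}$, and the logarithm is Lipschitz on that half-plane. Everywhere, $\|\lambda(x)\|_2\le C(1+d_0)$. Hence there are finite dimensional spaces $E_k$, independent of $w$, such that
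$$d(\lambda)(x)=\|(\log(1+g)-\Lambda)_+\|_{L^\infty(\Omega)}+\sum_k2^k\dist(\lambda(x),E_k)$$
satisfies $\bE'(d(\lambda)w)\le C$.

The function $d$ and the conditions \eqref{cl1}, \eqref{cl2} are convex in $\lambda$. The Hahn--Banach theorem and a weak limit give a single $\lambda$ with $d(\lambda)\le C$ almost everywhere. Its range is relatively compact, so it extends continuously to $K$. Finally add a constant. The $\mathrm{BMO}$ bound follows from \eqref{cl1}, which gives $\Lambda_t\le\Lambda+C$.
\end{proof}

A \emph{clock} is a test martingale with $\Lambda\ge0$ that satisfies \eqref{cl1}. Its level at time $t$ is $\ell_t=\sup_{s\le t}\Lambda_s$. We write $\ell=\ell_\infty$ and $\tau(a)=\inf\{t:\ell_t\ge a\}$. From \eqref{cl1},
\begin{equation}\label{cl3}
|\lambda_t-\ell_t|\le C,\qquad \bE_te^{\alpha\ell}\le C_\alpha e^{\alpha\ell_t}.
\end{equation}

\paragraph{Increments between Levels.}

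\begin{lemma}\label{look}
Fix a clock and a point $x$. For each integer $a$ let $R^a$ be a nonnegative continuous supermartingale on $[\tau(a),\infty]$ starting at $1$. Put
$$\Xi_n=\sup\{(\log R^a_t-(\ell_t-a))_+:\ \ell-n\le a\le\ell,\ t\ge\tau(a)\}.$$
Then $\Xi_n/n\to0$ in $L^q(e^\ell\bP)$ as $n\to\infty$, for each $q<\infty$, uniformly in all the data.
\end{lemma}

\begin{proof}
Take integers $a\le a'\le k+1\le a+n+1$. Consider the event that $R^a$ exceeds $e^{a'-1-a+y}$ before $\tau(a')$ and that $k\le\ell<k+1$. By \eqref{cl3} its probability is at most
$$C_\alpha\,\bP(\ell\ge a)\,e^{-(a'-a)-y}\,e^{-\alpha(k-a')}.$$
Multiply by $e^{k+1}$ and sum, using $\sum_ae^a\bP(\ell\ge a)\le C$. The set $\{\Xi_n>y\}$ then has $e^\ell\bP$-measure at most $C_\alpha n^2e^{(1-\alpha)n-y}$, for every $\alpha<1$.
\end{proof}

Let $\Delta$ denote the oscillation on $[\tau(a),\tau(a')]$, where $\ell-n\le a\le a'$. Let $M$ be a local martingale, $\theta>0$, $\|\Psi\|_{\mathrm{BMO}}\le1$, and let $\lambda'$ be another clock, taken at any point of $K$. Apply the lemma to the exponential supermartingales of $M$, to $\bE_te^{\gamma\la\Psi\ra}$, and to $\bE_te^{\alpha\ell'}$. We obtain
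\begin{equation}\label{incr}
\begin{gathered}
\Delta M\le C\theta\,\Delta\la M\ra+C\theta^{-1}(a'-a)+o(n),\\
\Delta\la\Psi\ra\le C(a'-a)+o(n),\qquad \Delta\ell'\le a'-a+o(n).
\end{gathered}
\end{equation}
The errors are uniform in $a,a'$ and are $o(n)$ in each $L^q(e^\ell\bP)$.

\section{Factorization through Projections on $H^\infty$}

In this section we deduce Theorem~\ref{main} from an intertwining property of $P$.

\begin{theor}\label{fact}
If $X$ is not injective, there are bounded operators $S$ and $R$ such that the following diagram commutes:
$$\begin{array}{ccc}H^\infty&\stackrel{\Id}{\longrightarrow}&H^\infty\\
S\downarrow&&\uparrow R\\
A&\stackrel{P}{\longrightarrow}&A\end{array}$$
\end{theor}

This gives Theorem~\ref{main}. If $X$ is injective, it is complemented in $L^\infty\cong\ell^\infty$, so $X\cong\ell^\infty$ by \cite{li}. Otherwise $X$ and $H^\infty$ embed complementably in each other. Since $H^\infty\cong\ell^\infty(H^\infty)$ by \cite{wo}, Pe\l czy\'nski's decomposition method gives $X\cong H^\infty$.

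Theorem~\ref{fact} rests on the next result, which is proved in Sections 4 and~5.

\begin{theor}\label{inner}
Assume that $X$ is not injective. Then there are $\delta>0$, a sequence of probability measures $m$ on $K$, bounded sequences $h,\chi$ in $A$, and sequences of unimodular functions $\zeta,\zeta'$ on $K$ with these properties:
\begin{enumerate}
\item $\|[\zeta^jhm]\|\to0$ for each $j\ge0$, and the distribution of $\zeta$ under $m$ tends to a measure with bounded density.
\item $\iint|\zeta(x)-\zeta'(y)|\,|\chi(y)|\,d\bar\nu_x(y)\,dm(x)\to0$.
\item $|\int\bar\zeta\,h\,P\chi\,dm|\ge\delta$.
\end{enumerate}
\end{theor}

Put $\mu=\chi\,\bar P^*(hm)$. By property 2,
\begin{equation}\label{inter}
\|\zeta'^j\mu-\chi\,\bar P^*(\zeta^jhm)\|\to0,\qquad j\in\mathbb Z .
\end{equation}
Hence $\|[\zeta'^j\mu]\|\to0$ for $j\ge0$, and $\lim|\int\bar\zeta'\,d\mu|\ge\delta$.

For $f\in H^1_0(\Omega')$ and $c\in2^{\mathbb Z}$, let $T_c$ be the first time at which $|f_r|=c$. Put $f^c=f_{T_{2c}}-f_{T_c}$. Then
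\begin{equation}\label{atoms}
f=\sum_cf^c,\qquad|f^c|\le3c\,1_{\{T_c<\infty\}},\qquad\sum_cc\,\bP'(T_c<\infty)\le C\|f\|_1 .
\end{equation}

\begin{lemma}\label{gw}
For $\delta>0$ there are $\delta'>0$ and $J$ with the following property. Let $f\in H^1_0(\Omega')$, and let $O$ be outer with $|f|\le|O|$ and $\|O\|_1\le1$. If $|\omega|=1$ and $|\bE'(\omega f)|\ge\delta$, then
$$\dist(\omega^jf^2/O,H^1_0)>\delta'\quad\text{for some }1\le j\le J.$$
\end{lemma}

\begin{proof}
Otherwise there is a sequence of counterexamples and there are $b_j\in H^{1/2}$, with $b_0=f^2$, such that $\bE'|b_j-\omega^jb_0|^{1/2}\to0$ for each $j$. Give the pairs $(x,c)$ the measure $\sum_cc\,\bP'$. By \eqref{atoms}, the inequality
$$|\bE'_{T_c}(\omega f^c)|\ge\eta c$$
holds on a set of measure at least $\eta$, where $\eta=\eta(\delta)$. By Doob's inequality in $L^2$, this set contains a point at which
$$\bE'_{T_c}|b_0|^{1/4}\le C\sqrt c,\qquad\bE'_{T_c}|b_j-\omega^jb_0|^{1/4}=o(\sqrt c).$$
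Condition on $\cF'_{T_c}$ at that point and scale to $c=1$.

The holomorphic function $b_1^j-b_jb_0^{j-1}$ tends to $0$ in $L^q$ for small $q$, hence so does its maximal function. The $b_j^*$ are bounded in probability, with limiting bounds independent of $j$. The local martingale $\log|b_{0,r}|$ starts at $0$ and is bounded above in probability, hence also below. Taking $j$-th roots for large $j$, we find that $\sup_r|b_{1,r}/b_{0,r}|<2$ with probability tending to $1$. Stop this quotient when its modulus reaches $2$. The result is a bounded holomorphic function which approximates $\omega$ in probability. Therefore $\bE'_{T_c}(\omega f^c)\to0$, a contradiction.
\end{proof}

Let $\cP_N\subset H^\infty$ denote the polynomials of degree at most $N$.

\begin{prop}\label{local}
Let $\psi\in A$ satisfy $\|\psi\|\le1$ and $\lim\int|1-\psi|\,d|\mu|\le\delta/2$. For all $N$ and $\e>0$ there are $S:\cP_N\to A$ and $R:A\to H^\infty$ with
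$$\|RP(\psi Sp)-p\|\le\e\|p\|,\qquad p\in\cP_N,$$
and $\|R\|,\|S\|\le C$. The constant does not depend on $\psi$, $N$ or $\e$.
\end{prop}

\begin{proof}
We first find contractions $S_0:\cP_n\to A$, with $n\to\infty$ slowly, such that
\begin{equation}\label{toep}
\int S_0(z^i)\,\bar\zeta'^j\psi\,d\mu\to c_{j-i}.
\end{equation}
Here $c_j=0$ for $j\le0$, and $|c_k|\ge1/C$ for some $k$.

Suppose that $\psi\mu\in L^1(\Omega')$. Choose $f_i\in H^1_0$ with $\|f_i-\zeta'^i\psi\mu\|\to0$. Choose an outer function $O$, of bounded $L^1$ norm, with
$$|O|\ge|f_0|+\sum_{i\le n}|f_i-\zeta'^if_0| .$$
Lemma~\ref{gw} gives $k\le J$ and $\phi$ in the unit ball of $A$ with $|\bE'(\bar\zeta'^k\phi f_0^2/O)|\ge1/C$. Then $S_0(z^i)=\phi f_i/O$ is a contraction satisfying \eqref{toep}.

In general, approximate $\zeta'$ and the phase of $\psi\mu$ by continuous functions. The matrices on the left of \eqref{toep}, of a fixed size and for all contractions $S_0$, form a convex set. Its support function is given by norms in $\cP_n\hat\otimes A^*$. By Lemma~\ref{transfer} there is an absolutely continuous model which retains our hypotheses and whose matrices are all close to this set. So the general case follows.

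Let $F$ be a Fej\'er kernel of slowly growing order, and put
$$R_0f=\sum_{j\ge1}\hat F(j)\,z^j\int\bar\zeta^jhf\,dm .$$
By property 1, $\|R_0\|\le C$. By \eqref{inter}, the $j$-th coefficient of $R_0P(\psi\chi S_0z^i)$ tends to $c_{j-i}$. In particular $(c_j)\in\ell^2$. Now take $q$ large and let $Sp=\chi S_0(p(z^q))$. To define $R$, apply $R_0/c_k$, extract the coefficients with indices $k,k+q,k+2q,\dots$, and take the de la Vall\'ee Poussin mean of order $N$.
\end{proof}

\begin{lemma}\label{cut}
For $\e>0$ there is $n$ with the following property. If $u_1,\dots,u_n\ge0$ in $L^\infty(\Omega')$ satisfy $\sum u_j\le1$, then there are $\psi_j\in A$ with
$$|\psi_j|\le\frac1{1+u_j},\qquad\frac1n\sum_j|1-\psi_j|\le\e .$$
\end{lemma}

\begin{proof}
Let $w>0$ be a probability density and let $q$ be large. Put $\gamma=\cos(\pi/q)$ and
$$O=(\sqrt w+i\cH\sqrt w)^{2/q},\qquad U_j=u_j|O|,\qquad \psi_j=\frac{\gamma O}{O+U_j+i\cH U_j}.$$
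Then $|\psi_j|\le\gamma/(\gamma+u_j)$ and $\sum_j\bE'(|\gamma-\psi_j|^qw)\le C_q$. For large $n$ this gives the second inequality in $w$-mean. The minimax theorem gives it pointwise.
\end{proof}

\paragraph{Proof of Theorem \ref{fact}.}
We construct $\Pi_k$ in the unit ball of $A$, starting with $\Pi_1=1$, such that
$$\lim\int|1-\Pi_k|\,d|\mu|\le(1-2^{1-k})\delta/2 .$$
Given $\Pi_k$, take $n$ large. Choose analytic polynomials $e_1,\dots,e_n$ of norm one with $\sum|e_j|\le2$. For large $q$, the maps $p\mapsto e_j\,p(z^q)$ have left inverses on $H^\infty$ of norm at most $2$: multiply by a trigonometric polynomial which almost norms $e_j$ in $L^1$, and extract the coefficients with index divisible by $q$.

Compose these maps with the operators of Proposition~\ref{local} for $\psi=\Pi_k$. We get uniformly bounded $S^j:\cP_k\to A$ and $R^j:A\to H^\infty$ with
$$\|R^jP(\Pi_kS^jp)-p\|\le2^{-k}\|p\|,\qquad|S^jp|\le Cu_j\|p\|,\qquad\sum_ju_j\le1 .$$
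By Lemma~\ref{cut}, some $j$ has $\lim\int|1-\psi_j|\,d|\mu|\le2^{-k}\delta/2$. Put $S_k=\Pi_kS^j$, $R_k=R^j$ and $\Pi_{k+1}=\Pi_k\psi_j$. Then
$$|S_kp|\le2C(|\Pi_k|-|\Pi_{k+1}|)\,\|p\| .$$
So $\sum S_kp_k$ converges weak$^*$ in $A$ for each bounded sequence $(p_k)$.

For $I\subset\mathbb N$, let $\beta_{k,i}(I)$ be the supremum of the modulus of the $i$-th coefficient of $R_kP\sum_{l\in I}S_lp_l$, over $\|p_l\|\le1$. These are uniformly bounded, finitely additive measures. By Rosenthal's lemma \cite{ro} and a diagonal argument we may pass to a subsequence for which
$$\lim_{l\to\infty}\ \sup_{k\ge l}\ \beta_{k,i}(\{l,l+1,\dots\}\setminus\{k\})=0\qquad\text{for each }i .$$
We may also assume that $\lim_kR_kPS_l$ exists coefficientwise for each $l$. With $F_l$ the Fej\'er means, define
$$Sf=\sum_{l\text{ even}}S_lF_lf,\qquad R=\lim_{k\text{ even}}R_k-\lim_{k\text{ odd}}R_k ,$$
where the limits are pointwise weak$^*$ ultralimits. The terms with $l\ne k$ contribute equally to both limits. Hence $RPS=\Id$. \qed

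\section{The Speed of a Projection}

In this section we use $P^2=P$ to find a part of $P$ with speed close to $1$.

Write $\EE=\bE\otimes\bE'$. Martingales and stopping times refer to the variable $z$ and may depend on $x$. Given stopping times $\tau\le\tau'$ and a martingale $M$ stopped at $\tau'$, put
$$\hat M_t=2\int_{\tau\wedge t}^{t}\bar\partial M\,d\bar Z .$$

\begin{theor}\label{flat}
Assume that $X$ is not injective. There is $\delta>0$ such that, for infinitely many $n$, there are sequences of numbers $L\to\infty$, stopping times $\tau\le\tau'$, and martingales $W\ge0$ and $D$ on $\Omega\times\Omega'$ with the properties below. The martingales are stopped at $\tau'$ and vanish on $\{\tau'=\infty\}$. The constants do not depend on $n$. We write $Q=W\,\bP\otimes\bP'$ and $W^*=\sup_{t\ge\tau}W_t$.
\begin{enumerate}
\item[(A)] $\EE(W+|D|^2/W)\le C$. Both $L^{-1}\log(W/W_\tau)$ and $L^{-1}\log(W^*/W_\tau)$ tend to $1$ in $L^2(Q)$.
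\item[(B)] There are antiholomorphic martingales $g,h$, starting at $0$ and with values in $H^1_0(\Omega')$, such that
$$\EE(g-\hat W)^*+\EE(h-\hat D)^*=o(L).$$
\item[(C)] There are $\cF_\tau$-measurable functions $\rho,p$ of $(z,x,y)$, with $0\le\rho\le1$ and $|p|\le C$, such that $f=\int\rho^np\,d\nu_x(y)$ satisfies $|\EE(fD)|\ge\delta$.
\item[(D)] There is a clock $\lambda=\lambda(x)$, and there are a clock $\lambda'=\lambda'(y)$ and a test martingale $\Psi=\Psi(y)$ related by \eqref{cl2}, such that the following holds off a set of $Q\otimes\bar\nu$-measure $o(1)$. We have $\ell_\tau\ge2L$ and $\ell_{\tau'}-\ell_\tau=L+o(L)$. Uniformly for $\tau\le t\le\tau'$ and $s\le t$ with $\ell_t-\ell_s\le2L$,
\begin{equation}\label{lin}
\begin{aligned}
\lambda'_t-\lambda'_s&=\rho\,(\lambda_t-\lambda_s)+o(L),\\
\Psi_t-\Psi_s&=p\,(\lambda_t-\lambda_s)+o(L).
\end{aligned}
\end{equation}
\end{enumerate}
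\end{theor}

The assumption on $X$ enters through the following lemma.

\begin{lemma}\label{inj}
Suppose that $\|F\|_\wedge\le C\|F\|_1$ for all holomorphic $F$ of mean zero with values in $P^*A^*$. Then $X$ is injective.
\end{lemma}

\begin{proof}
It suffices to extend $P:A\to H^\infty(\bT)$ to an operator from $C(K)$ into $H^\infty(\bT)$. For $r<1$ and $u\in\bT$, let $F(u)\in P^*A^*$ be the functional $f\mapsto(Pf)(ru)$. By duality, the extension exists if
$$\Big|\int_\bT\la F,\Phi\ra\Big|\le C\int_\bT\|\Phi-\Phi'\|$$
for $\Phi\in L^\infty(\bT)\otimes A$ and $\Phi'\in H^\infty_0(\bT)\otimes C(K)$, uniformly in $r$.

Let $O$ be outer with $|O|=\|\Phi-\Phi'\|+\e$. Transfer $OF$ to $\Omega$, apply the hypothesis, and keep the holomorphic part of the kernel. Back on $\bT$ this gives a lifting $G\in H^1(\bT;C(K)^*)$ of $OF$ with $\|G\|_1\le C\|O\|_1$. Then
$$\Big|\int_\bT\la F,\Phi\ra\Big|=\Big|\int_\bT\la G/O,\Phi-\Phi'\ra\Big|\le\|G\|_1.\qedhere$$
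\end{proof}

\paragraph{Scenes and Slopes.}
Let $L$ run through the powers of $2$. A \emph{scene} is a sequence of pairs $(\lambda,w)$, where $\lambda$ is a clock and $w\ge0$ is a measure on $K$ of bounded mass. Let $\mathbb Q$ be the ultraproduct (Loeb measure) of the measures $e^\ell\,\bP\otimes w$. For $b>0$ we call $\tau(\ell-bL)$ the time at depth $b$.

Let $\Psi$ be a sequence of martingales with uniformly bounded $\mathrm{BMO}$ norms. By \eqref{incr}, the function
$$b\mapsto\lim L^{-1}(\Psi_\infty-\Psi_{\tau(\ell-bL)})$$
is almost surely Lipschitz. Its derivative $\dot\Psi$ is the \emph{slope} of $\Psi$, and $|\dot\Psi|\le C\lim\|\Psi\|$. If we evaluate $\Psi$ at $y$ instead of $x$, we get a slope $\dot\Psi(y)$ on the ultraproduct of the measures $e^\ell\,\bP\otimes w\otimes\bar\nu$. The slope of a clock lies in $[0,1]$.

A \emph{density} is an element $\sigma$ of $L^1(\mathbb Q\otimes db)$. Put
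$$\|\sigma\|_\wedge=\sup\Big|\int\sigma\dot\Psi\Big|,$$
over all sequences of test martingales with $\|\Psi\|\le1$. Let $\cT$ consist of the densities that annihilate the slopes of all holomorphic test martingales.

\paragraph{Enlarging a Scene.}
By Lemma~\ref{clock}, any bounded sequence of positive measures $g\,\bP\otimes w_1$ is dominated by the measures of a scene of comparable mass. For this we first normalize to $\bE g=1$ and approximate by data which are locally constant in $x$. At each index the error can be made as small as we wish, and we shall not record it.

Suppose that one scene dominates another. Apply the last estimate in \eqref{incr} in both directions. It shows that the two clocks have the same increments up to $o(L)$, almost everywhere in the smaller scene. So depths and slopes agree, and a density on the smaller scene is also a density on the larger one, with the same norms. We pass to larger scenes whenever convenient.

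\paragraph{Elementary Densities.}
For dyadic $\e$ put $\tau_i=\tau(i\e L)$. Take uniformly bounded functions $\sigma_i(z,x)$, finitely many at each index, which vanish unless $(i+1)\e L\le\ell\le i\e L+CL$. They define the density which equals $\sigma_i$ when $i\e L\le\ell-bL<(i+1)\e L$. Such \emph{elementary} densities are dense in $L^1$, and they remain elementary for finer grids. Put $\kappa^i=\sigma_ie^\ell$ and
$$k_\sigma=L^{-1}\sum_i(\kappa^i_{\tau_{i+1}}-\kappa^i_{\tau_i})\,w .$$
Then
\begin{equation}\label{elem}
\|[k_\sigma]\|_1=O(1/L),\qquad\la k_\sigma,\Psi\ra\to\int\sigma\dot\Psi .
\end{equation}

\paragraph{Filters.}
Let $\xi$ be an adapted process which converges to a continuous function of the depth, locally uniformly and with bounded moments. Then the slope of $\int\xi\,d\Psi$ is this function times $\dot\Psi$. To see this, freeze $\xi$ at the times $\tau_i$ and estimate the error by \eqref{incr} with $\theta$ large. We apply this to
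\begin{equation}\label{filter}
\xi_t=\frac1{\e L}\,e^{-\lambda_t/\e L}\int_0^te^{\lambda_s/\e L}\,d\Psi_s .
\end{equation}
Cut the integral at the times $\tau_i$. Then $\xi_t$ is a geometric sum of increments of a $\mathrm{BMO}$ martingale. By \eqref{incr}, its supremum over the depths up to $b$ has $L^q$ norm $O(1+b)$. Its limit at depth $b$ is
\begin{equation}\label{filterlim}
\int_0^\infty e^{-u}\,\dot\Psi(b+\e u)\,du .
\end{equation}
This tends to $\dot\Psi(b)$ boundedly and almost everywhere as $\e\to0$.

The filter \eqref{filter} is analytic in $x$, although the times $\tau(a)$ are not. If $\Psi$ is evaluated at $y$, it is analytic in both variables. Indeed, finite rank approximations of $\lambda,\Psi$ and Riemann sums approximate $\xi_t$ in $L^q(\Omega)$, uniformly on $K\times K$, by functions with values in $A\otimes A$.

\begin{lemma}\label{repr}
Suppose that $\|F\|_\wedge\le1$ and $\|F\|_1=O(1/L)$. Then there is a density $\sigma$ on some scene, with $\|\sigma\|_1\le C_0$, such that $\lim\la F,\Psi\ra=\int\sigma\dot\Psi$ for all $\Psi$. The constant $C_0$ is absolute.
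\end{lemma}

\begin{proof}
Choose $L'=\e L$ with $L'\|F\|_1\le1$. Choose kernels $Gw$ and $\kappa w$ for $F$, and a scene of mass at most $C$, such that
$$\la G\ra^{1/2}+L'|\kappa|\le e^\Lambda .$$
Then $\la G\ra_t^{1/2}\le e^{\ell_t}$, and so $\int e^{-\ell_t}d\la G\ra_t\le2e^\ell$.

Put $\tilde G=\int e^{-\lambda_t/L'}dG_t$ and let $\xi$ be the filter \eqref{filter}. Then $\bE(G\Psi)=L'\,\bE(\xi_\infty e^{\lambda/L'}\tilde G)$. Since $\xi_\infty$ is $A$-valued,
$$\la F,\Psi\ra=\int\bE(\xi_\infty V)\,dw,\qquad V=L'\kappa+L'(e^{\lambda/L'}\tilde G-G).$$
For an integer $a$ let $G^a$ be the increment of $G$ on $[\tau(a),\tau(a+1)]$, and put $Y^a=L'\int(e^{(a-\lambda_t)/L'}-1)\,dG^a_t$. The integrand, with the factor $L'$, is bounded by \eqref{cl3}. We have
$$V=L'\kappa+\sum_{a\le\ell}\Big(e^{(\lambda-a)/L'}Y^a+L'(e^{(\lambda-a)/L'}-1)\,G^a\Big).$$
Both coefficients are at most $Ce^{(\ell-a)/4}$. By the Cauchy--Schwarz inequality,
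$$\bE(|V|^2e^{-\ell})\le C+C\sum_ae^{-a}\,\bE|G^a|^2\le C .$$
By \eqref{filterlim}, the density $\sigma=\e^{-1}e^{-b/\e}\lim Ve^{-\ell}$ is as required.
\end{proof}

Combine this lemma with \eqref{dual} and \eqref{elem}. For every density $\sigma$ and every $\eta>0$ we get a density $\sigma'$, on a larger scene, with
\begin{equation}\label{minimal}
\|\sigma-\sigma'\|_\wedge=0,\qquad\|\sigma'\|_1\le C_1\|\sigma\|_\wedge+\eta .
\end{equation}

\begin{lemma}\label{module}
Let $\Psi_1,\dots,\Psi_m$ be bounded sequences of test martingales, each evaluated at $x$ or at $y$. Put $f=\int\dot\Psi_1\cdots\dot\Psi_m\,d\nu_x(y)$. Then $\int\sigma f=0$ in each of the following cases:
\begin{enumerate}
\item $\sigma\in\cT$ and $\Psi_1$ is holomorphic.
\item $\|\sigma\|_\wedge=0$.
\end{enumerate}
The same holds with $\delta_x$ in place of $\nu_x$.
\end{lemma}

\begin{proof}
Consider the first case. Choose an elementary $\sigma'$ with $\|\sigma-\sigma'\|_1<\eta$. By \eqref{dual}, the antiholomorphic part of $[k_{\sigma'}]$ has $\|\cdot\|_\wedge\le C\eta$. Enlarge the scene, with mass bounded independently of $\eta$, so that this part has a kernel $Gw$ with $\la G\ra_t^{1/2}\le\eta e^{\ell_t}$.

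Let $\xi$ be the product of the filters of $\Psi_2,\dots,\Psi_m$ with parameter $\e$. The martingale
$$M=\int\Big(\int\xi\,d\Psi_1\Big)d\nu_x(y)$$
is holomorphic and $A$-valued. Hence $\la k_{\sigma'},M\ra=\la Gw,M\ra$. For fixed $x$ and $y$, Fefferman's inequality gives
\begin{align*}
\Big|\bE\Big(G\int\xi\,d\Psi_1\Big)\Big|&\le C\,\bE\Big(\int|\xi|^2d\la G\ra\Big)^{1/2}\\
&\le C\eta\,\bE\Big(e^\ell\sup_t|\xi_t|e^{(\ell_t-\ell)/2}\Big)\le C_\e\eta .
\end{align*}
On the other hand $\la k_{\sigma'},M\ra\to\int\sigma'f_\e$. Here $f_\e$ is obtained from $f$ by replacing $\dot\Psi_2,\dots,\dot\Psi_m$ with the means \eqref{filterlim}. It does not depend on the enlargement. Let $\eta\to0$ and then $\e\to0$.

In the second case use all of $[k_{\sigma'}]$ instead of its antiholomorphic part.
\end{proof}

\paragraph{Weighting by Speed.}
Given a scene, choose a second scene, with clock $\lambda'$, which dominates its image under $\bar\nu$. The \emph{speed} is $\rho=\dot\lambda'(y)\in[0,1]$. It does not depend on the choice of the second scene.

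Depth $b$ at $x$ corresponds to depth $b'=\int_0^b\rho$ at $y$. By the chain rule, $\dot\Psi(y)$ equals $\rho$ times the slope of $\Psi$ in the second scene at depth $b'$. In particular $|\dot\Psi(y)|\le C\rho$, and speeds multiply along two consecutive steps $x\to y\to y'$.

For $n\ge1$ let $P_n\sigma$ be the image of the measure $\sigma\rho^{n+1}\,d\mathbb Q\,d\nu\,db$ under $(z,x,y,b)\mapsto(z,y,b')$. This is a density on the second scene, and
\begin{equation}\label{Pn}
\int(P_n\sigma)\,\dot\Psi=\int\sigma\int\rho^n\,\dot\Psi(y)\,d\nu_x(y).
\end{equation}

\begin{prop}\label{speed}
If $X$ is not injective, then for infinitely many $n$ there is $\sigma\in\cT$ with $\|\sigma\|_1\le1$ and $\|P_n\sigma\|_\wedge>1/(2C_1)$.
\end{prop}

\begin{proof}
By Lemma~\ref{module}, $P_n$ preserves $\cT$, and it preserves the densities with $\|\sigma\|_\wedge=0$. We claim that
\begin{equation}\label{idem}
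\|P_nP_n\sigma-P_n\sigma\|_\wedge=0 .
\end{equation}
Take a scene, with clock $\lambda''$, which dominates the images after one step and after two steps. Since speeds multiply,
$$\int(P_nP_n\sigma)\,\dot\Psi=\int\sigma\iint\dot\lambda''(y')^n\,\dot\Psi(y')\,d\nu_y(y')\,d\nu_x(y).$$
The slopes on the right are limits of difference quotients, taken at times which depend only on $(z,x)$. Products of such quotients are analytic in $y'$. As $P^2=P$, we may replace the two integrations by one. This proves \eqref{idem}.

Suppose that the conclusion fails for some $n$. By \eqref{minimal}, $\|P_n\sigma\|_\wedge\le\frac12\|\sigma\|_\wedge$ on $\cT$. Apply this to $P_n\sigma$ and use \eqref{idem}. We get $\|P_n\sigma\|_\wedge=0$ for all $\sigma\in\cT$.

Suppose that this happens for all large $n$. By the Weierstrass theorem, the right side of \eqref{Pn} still vanishes when $\rho^n$ is replaced by any continuous function of $\rho$ which is zero at $0$. Since $|\dot\Psi(y)|\le C\rho$, it vanishes when $\rho^n$ is replaced by $1$. So every $\sigma\in\cT$ annihilates the slope of every $P\Psi$.

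But Lemma~\ref{inj} gives holomorphic $F=P^*F$ with $\|F\|_\wedge=1$ and $\|F\|_1\le1/L$. The density from Lemma~\ref{repr} belongs to $\cT$. Thus $\la F,\Psi\ra=\la F,P\Psi\ra\to0$ for all $\Psi$, which contradicts \eqref{dual}.
\end{proof}

\paragraph{Proof of Theorem \ref{flat}.}
Take $n$ and $\sigma$ from Proposition~\ref{speed}. Take $\|\Psi\|\le1$ such that
$$f=\int\rho^n\dot\Psi(y)\,d\nu_x(y)\quad\text{satisfies}\quad\Big|\int\sigma f\Big|\ge\frac1{2C_1}.$$
Choose $\lambda'$ so that \eqref{cl2} holds as well. We may assume that $\sigma=0$ for $b>\lim\ell/L$, where all slopes vanish.

\emph{A positive density.} Let $\mathcal A$ be the closure in $L^2(|\sigma|)$ of the unital algebra generated by the slopes of test martingales. Let $v$ be the orthogonal projection of $\overline{f\sigma}/|\sigma|$ onto $\mathcal A$. Thus
$$\int a\bar v\,|\sigma|=\int af\sigma,\qquad a\in\mathcal A .$$
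Put $\mu=|v|^2|\sigma|$ and $\beta=v\sigma$. By Lemma~\ref{module}, $\beta$ and $f\beta$ lie in $\cT$. Taking $a=v\dot\Phi$ with $\Phi$ holomorphic shows that $\mu\in\cT$. Taking $a=1$ and $a=v$ gives
$$(2C_1)^{-2}\le\int\mu=\int\beta f\le C,\qquad\int|\beta|^2/\mu\le1 .$$
Approximate $\sqrt\mu$ and $\beta/\sqrt\mu$ in $L^2$. This yields elementary densities $\mu'\ge0$ and $\beta'$, within $\eta$ of $\mu$ and $\beta$, with $\int|\beta'|^2/\mu'\le2$.

Now refine the grid, so that $\e$ is small depending on $\eta$. Discard the indices $i<3$. Let $W^i$ and $D^i$ be the martingales of $\mu_ie^\ell w$ and $\beta_ie^\ell w$, stopped at $\tau_{i+1}$. We verify (A)--(D) for $[\tau_i,\tau_{i+1}]$ in the average $\e\sum_i$, with $\e L$ in the role of $L$.

\emph{Property} (A). The upper bounds for the logarithms are Lemma~\ref{look}, applied to $W^i_t/W^i_{\tau_i}$. For the lower bound, note that $W^i$ vanishes off $\{\tau_{i+1}<\infty\}$. By \eqref{cl3}, this event has probability at most $C_\alpha e^{-\alpha\e L}$ given $\cF_{\tau_i}$. So the set where $\log(W^i/W^i_{\tau_i})<\alpha\e L-s$ carries at most the fraction $C_\alpha e^{-s}$ of $W^i$.

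\emph{Property} (B). Let $\Phi_i$ be holomorphic test martingales of norm at most $1$. Put
$$\Phi=\sum_i\int_{\tau_i}^{\tau_{i+1}}d\Phi_i,\qquad\Phi^u=\sum_i\int u\Big(\frac{\lambda_t}{\e L}-i\Big)\,d\Phi_i ,$$
where $u$ is the convolution of $1_{[0,1]}$ with a Gaussian. By \eqref{cl3} both are bounded in $\mathrm{BMO}$, and $\Phi^u$ is a holomorphic test martingale. As the variance tends to zero, $\dot\Phi^u\to\dot\Phi$ boundedly and almost everywhere. Hence $\int\mu\dot\Phi=0$ and $|\int\mu'\dot\Phi|\le C\eta$. By \eqref{dual},
$$\lim\ \e\sum_i(\e L)^{-1}\|[\hat W^i]\|_\wedge\le C\eta .$$
The same argument applies to $D^i$.

\emph{Properties} (C) \emph{and} (D). Define $\rho$ and $p$ as the increments of $\Lambda'$ and $\Psi$ over $[\tau_{i-1},\tau_i]$, divided by $\e L$ and truncated to the required ranges. Lipschitz functions are differentiable almost everywhere. So, as $\e\to0$, these quantities converge to the slopes, and \eqref{lin} holds with relative error tending to zero in measure. Also $\e\sum_i\int\bE(D^i\int\rho^np\,d\nu)$ is close to $\int\beta f$.

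\emph{Conclusion.} By Chebyshev's inequality, at a large index there is a single $i$ for which the pairing is comparable to $\int\bE(W^i+|D^i|^2/W^i)$ and all errors are small relative to it. Normalize this mass to one.

It remains to make $w$ absolutely continuous. Choose a fine clopen partition of $K$. Replace $W/w$, $D/w$, $\tau$, $\tau'$, $\rho$ and $p$ by their values at sample points of the partition. By Lusin's theorem and the continuity of $\lambda,\lambda',\Psi$, this changes the errors arbitrarily little. Then (A), (C) and (D) depend, up to such errors, only on the masses which $w$, $w\otimes\nu$ and $w\otimes\bar\nu$ give to finitely many clopen sets. These masses are weak$^*$ continuous in $w$. Lemma~\ref{transfer}, with $E_k=\mathcal M^1$, now replaces $w$ by a function in $L^1(\Omega')$ and provides $g$ and $h$. Let $\eta\to0$ to obtain the sequence. \qed

\section{Construction of the Inner Function}

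In this section we derive Theorem~\ref{inner} from Theorem~\ref{flat}. Pass to a diagonal sequence along which $n\to\infty$ slowly. Put
$$G=i\Im\hat W_\infty,\qquad\Theta_c=\frac{G-c}{G+c},\qquad c\in2^{\mathbb Z}.$$
We show that $\Theta_c$ is almost an inner function of $x$, and that $y$ determines $G$ up to an unknown factor. We then remove this factor by comparing two values of the parameter $z$.

Give the triples $(z,x,c)$ the measure $\mm=L^{-1}\sum_cc\,\bP\otimes\bP'$. A sequence of sets is \emph{negligible} if its measure tends to zero. For sets involving $y$ we use $\mm\otimes\bar\nu$. For $b\ge0$ we have
\begin{equation}\label{weak}
\mm\{b>\eta c\}\le\frac{2\,\EE b}{\eta L}.
\end{equation}
Thus $W_\tau/c$, $W/c$, $(g-G)/c$ and $(h-\hat D)/c$ tend to zero in measure.

If $\|M\|_{\mathrm{BMO}}\le1$ for each $x$, the John--Nirenberg inequality gives
\begin{equation}\label{jn}
Q\{|M_{\tau'}-M_\tau|>C\log(W/W_\tau)+Cs\}\le Ce^{-s}.
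\end{equation}
By duality and (A), every martingale $D'$ stopped at $\tau'$ satisfies
\begin{equation}\label{hone}
\EE(\hat D')^*\le CL\,\EE|D'|+o(L)\,\big(\EE|D'|^2/W\big)^{1/2}.
\end{equation}
In particular $\EE(\hat W^*+\hat D^*+W^*)\le CL$.

\begin{lemma}\label{herg}
There are uniformly bounded functions, holomorphic in $x$, whose difference from $\Theta_c$ tends to zero in $\mm$-measure.
\end{lemma}

\begin{proof}
Let $\Upsilon$ be the logarithmic potential of normalized area on the disc $\Delta=\{|u+1|\le1/2\}$. The function $g/c$ is a conformal martingale starting at $0$ in each of the two variables. We compute $\EE\Upsilon(g/c)-\Upsilon(0)$ in two ways.

By It\^o's formula in $x$, it is a constant times $\EE a_c$. Here $a_c$ is the quadratic variation which $\bE'_r(g/c)$ accumulates inside $\Delta$.

In the variable $z$ we have $\Re g_t\ge-b$, where $b=W_\tau+(g-\hat W)^*$. So $g_t/c$ can visit $\Delta$ only if $b\ge c/2$. Until the first visit, $\Upsilon(g_t/c)$ is a martingale. Therefore
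$$\EE a_c\le C\,\EE\big(1_{\{b\ge c/2\}}\log(2+|g|/c)\big),$$
and
$$\sum_cc\,\EE a_c\le C\,\EE\big(b+\sqrt{b|g|}\,\big)=o(L).$$
Let $\phi$ be smooth and equal to $(u-1)/(u+1)$ outside $\Delta$. Expand $\phi(\bE'_rg/c)$ by It\^o's formula. The antiholomorphic term and the drift are controlled by $a_c$, so they tend to zero in measure, uniformly in $r$. Stop the holomorphic term when its modulus reaches $\|\phi\|_\infty+1$. Since $\phi$ is Lipschitz and $\Theta_c=\phi(G/c)$, the lemma follows.
\end{proof}

Let $\alpha\to1$ slowly, and put
$$R_t=\bE_te^{\alpha\Lambda'(y)},\qquad \tilde R_t=2\int_0^t\bar\partial R\,d\bar Z .$$
These processes do not depend on $x$. Call $(z,x,y)$ \emph{fast} if $\rho\ge1-n^{-1/2}$.

\begin{lemma}\label{common}
Fix $\e>0$. Off a negligible set, the following holds at all times $t\in[\tau,\tau')$ with $W_t\ge\e c$. We have $\ell_\tau\ge2L$, the relations \eqref{lin} hold at time $t$, and at fast points
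\begin{equation}\label{comm}
\Big|\hat W_\infty-\hat W_t-\frac{W_t}{R_t}(\tilde R_\infty-\tilde R_t)\Big|\le\e c .
\end{equation}
\end{lemma}

\begin{proof}
Under $Q$, the quotient $V=R/W$ is a positive local martingale on $[\tau,\tau']$. Write $\log(V/V_\tau)=U-\la U\ra/2$. By (A), (D) and \eqref{cl3}, $\log(V_{\tau'}/V_\tau)\ge-o(L)$ in probability at fast points. The variable $U-\la U\ra/4$ is bounded above in probability. Hence $\la U\ra_{\tau'}=o(L)$ in probability at fast points.

Fix $\eta$ much smaller than $\e^2$. Let $t_0$ be the first time after $\tau$ with $W_t\ge\e c$. Let $t_1$ be the subsequent exit time of $W$ from $(\eta c,c/\eta)$. We have $\mm\{t_0<\infty\}\le C/\e$. Off a negligible set, $W_\tau<\e c$ and $t_1<\tau'$.

For events in $\cF_{t_1\wedge\tau'}$ contained in $\{t_0<\infty\}$ we have $\eta c\,\bP\otimes\bP'\le Q$. By (A), the number of $c$ with $W_\tau<\e c\le W^*$ is $O(L)$ in $L^2(Q)$. Consequently the failure of (D) before $t_1$ is negligible. The intervals $[t_0,t_1]$ for different $c$ have bounded overlap. Consequently $\la U\ra_{t_1}-\la U\ra_{t_0}\to0$ in measure at fast points.

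At those points, then, $V_t/V_{t_0}\to1$ and $(R_t/V_{t_0}-W_t)/c\to0$ in measure, uniformly on $[t_0,t_1]$. The quadratic variation of the last martingale tends to zero as well, and so does its antiholomorphic part. This gives \eqref{comm} with $t_1$ in place of $\infty$ and with error $o(c)$.

The exit at $t_1$ occurs at the upper end with conditional probability at most $\eta$. After an exit at the lower end, both $W$ and $R/V_{t_0}$ start from about $\eta c$. By the weak type inequalities, they and their antiholomorphic parts then move by less than $\sqrt\eta\,c$, except with conditional probability $C\sqrt\eta$. Now let $\eta\to0$.
\end{proof}

For fixed $z$, decompose $h=\sum_ch^c$ as in \eqref{atoms}, with stopping times $T_c$ in the variable $x$.

\begin{lemma}\label{cells}
There are an integer $k$, a number $\eta_0>0$, and sets $\cC$ with $\mm(\cC)\ge\eta_0$, on which $T_c<\infty$,
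\begin{equation}\label{cell}
|\bE'_{T_c}(h^cf\,\Theta_c^k)|>\eta_0c,
\end{equation}
and $\bP'_r(|G|\ge\eta_0c)\ge1/2$ for all $r\ge T_c$.
\end{lemma}

\begin{proof}
The antiholomorphic martingale $Y=W_\tau+\hat W$, $t\ge\tau$, has real part $W$. So $M=\log(Y/W_\tau)$ has bounded imaginary part and is bounded in $\mathrm{BMO}$. We have $|Y|\ge W$. The weak type inequality gives
$$Q\{|Y|>e^{(1+2\eta)L}W_\tau,\ W\le e^{(1+\eta)L}W_\tau\}\le Ce^{-\eta L}.$$
Together with (A) and \eqref{jn}, this shows that $M/L\to1$ in $L^2(Q)$. Since $f$ is $\cF_\tau$-measurable,
$$\EE(f\hat D\arg Y)=i\,\EE(fD\bar M)=iL\,(\EE(fD)+o(1)).$$
By (B) and (C) we conclude that
\begin{equation}\label{pair}
\lim\Big|\int\frac{h^c}c\,f\arg Y\,d\mm\Big|\ge\delta .
\end{equation}
The integrand is bounded and is supported on $\cC_0=\{T_c<\infty\}$, a set of bounded measure.

We claim that $\log(|G|/c)$ is bounded in measure on $\cC_0$. The upper bound is \eqref{weak}. The lower bound takes three steps.

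First, $\bE'_{T_c}\log|h/c|\ge0$ on $\cC_0$, and $\int\log^+|h/c|\,d\mm\le C$. So $|\hat D|\ge\eta c$ on $\cC_0$, off a set whose measure is small with $\eta$.

Second, split $D=D_1+D_2$, where $D_1=D\,1_{\{|D|\le sW\}}$. By \eqref{hone}, $\EE\hat D_2^*\le(C/s+o(1))L$. Stop $\hat D_1$ when $W$ reaches $\eta'c$. Its second moment is then at most $Cs^2\,\EE\min(W^*,\eta'c)^2$. Hence
$$\lim\mm\{|\hat D|\ge\eta c,\ W^*<\eta'c\}\le\frac C{s\eta}+\frac{Cs^2\eta'}{\eta^2}.$$
This is small for suitable $s$ and $\eta'$.

Third, $|Y_t|\ge\eta'c$ at the first time when $W_t\ge\eta'c$. As $M\in\mathrm{BMO}$, the later change of $\log|Y|$ has exponential tails. This proves the claim.

By the claim, $\arg Y$ can be approximated in measure on $\cC_0$ by trigonometric polynomials in $\Theta_c$ which are bounded by $\pi/2$ and independent of the index. So \eqref{pair} holds, with a smaller $\delta$, for some power $\Theta_c^k$ in place of $\arg Y$. This gives \eqref{cell} on a set of measure bounded below. The last assertion follows from the claim and Doob's inequality, after decreasing $\eta_0$.
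\end{proof}

\paragraph{Proof of Theorem \ref{inner}.}
Round the times $T_c$ up to a fine finite grid, and replace $h^c$ by $h^c-\bE'_{T_c}h^c$. Lemma~\ref{cells} remains valid with a smaller $\eta_0$. From now on $r$ runs through this grid. Fix a large even integer $N$. Constants below do not depend on $N$.

\emph{Choice of the times.} Put
$$B_t=\sup_{s\le t,\ r}\big(\bE'_r|\hat W_s|^{1/2}\big)^2 .$$
Then $\EE B_\infty\le CL$. For dyadic $d$ let $t_d=\inf\{t:B_t>d\}$, and define
$$\kappa_d(t,r)=\sum_{2^{N/2}d<c\le2^Nd}c\ \bP_t\big\{\bP'_r(|G|\ge\eta_0c)\ge1/2\big\}.$$
Fix $x$, $d$ and the path of $z$ up to time $t_d$. Let $r^*$ be the largest $r$ with $\kappa_d(t_d,r)\le\eta Nd$, if there is one. If $(z,x,c)\in\cC$ and $\kappa_d(t_d,T_c)\le\eta Nd$, then $T_c\le r^*$. So $\bP'_{r^*}(|G|\ge\eta_0c)\ge1/2$ by Lemma~\ref{cells}. Summing over the same range of $c$, we get
$$\sum_cc\ \bP_{t_d}\{(z,x,c)\in\cC,\ \kappa_d(t_d,T_c)\le\eta Nd\}\le\kappa_d(t_d,r^*)\le\eta Nd .$$
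Integrate over $\{t_d<\infty\}$ and sum over $d$. The total is at most $C\eta NL$. Each point of $\cC$ has $N/2$ admissible values of $d$, and $t_d<\infty$ for all of them. Fix $\eta$ small compared with $\eta_0$. Then on half of $\cC$ there is an admissible $d$ with $\kappa_d(t_d,T_c)>\eta Nd$. For $r=T_c$ and a rational $t$ slightly less than $t_d$,
\begin{equation}\label{choice}
\kappa_d(t,r)>\eta Nd,\qquad\bE'_r|\hat W_t|^{1/2}\le\sqrt d .
\end{equation}
Apply Doob's inequality in both variables to the negligible sets met above, and remove a further negligible set. At the remaining points, all our statements on convergence in $\mm$-measure hold, at the levels $c$ and $d$, in probability for both $\bP_t\otimes\bP'_r$ and $\delta_z\otimes\bP'_r$. In what follows, ``most'' means outside a set whose limiting measure tends to zero as $N\to\infty$.

\emph{A second parameter.} Let $z'$ be a continuation of $z$ after time $t$, with law $\bP_t$. Put
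$$\theta(z')=\bE'_r\Theta_d(z',\cdot),\qquad\Gamma=d\,\frac{1+\theta}{1-\theta}.$$
By Lemma~\ref{herg}, $\bE'_r\Theta_d^j-\theta^j\to0$ for $j\ge1$. So the law of $G(z',\cdot)$ under $\bP'_r$ is asymptotically the harmonic measure of the right half-plane at $\Gamma$. For that measure the median of the modulus is $|\Gamma|$. Hence \eqref{choice} gives, for the limit law of $\Gamma/d$,
\begin{equation}\label{big}
\bE\min(|\Gamma|/d,\,2^N)\ge N/C .
\end{equation}
Next consider $(\hat W_s-d)/(\hat W_s+d)$, stopped when $\Re\hat W_s=-d/2$. It is a bounded antiholomorphic martingale, and it is stopped only on a negligible set. Averaging in $x$, we see that in the limit $\bE\theta^j=\theta_0^j$. Here $\theta_0$ is the limit of the $\bP'_r$-mean of this martingale at time $t$. By \eqref{choice}, $\Re(1-\theta_0)\ge1/C$. Thus $\Gamma/d$ is finite in the limit, and Fatou's lemma gives $\bE\Re\Gamma/d\le C$.

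Compare this with \eqref{big}. With probability at least $2^{-N}$,
$$|\Gamma|>\sqrt N\,(d+\Re\Gamma).$$
For such $z'$, the quotient $\hat W_\infty(z',x)/\Gamma$ is close to $1$ for most $x$.

Suppose that $x$ violates the condition
\begin{equation}\label{alive}
\tau\le t<\tau'\quad\text{and}\quad W_t\ge8^{-N}c .
\end{equation}
By the weak type inequality, $|\hat W_\infty-\hat W_t|\ge d$ then has $\bP_t$-probability at most $C4^{-N}+o(1)$, on average over such $x$. So we can choose $z'$ as above in such a way that, in addition, most $x$ satisfy \eqref{alive}, and that Lemma~\ref{common}, with $\e=8^{-N}$, applies to both $z$ and $z'$ for most $(x,y)$.

Divide the two relations \eqref{comm}. The unknown factor $W_t/R_t$ cancels. By \eqref{choice}, $\hat W_t$ is small compared with $c$ and with $|\Gamma|$ for most $x$. Define
$$G'(y)=i\Im\Big(\Gamma\,\frac{\tilde R_\infty(z,y)-\tilde R_t(z,y)}{\tilde R_\infty(z',y)-\tilde R_t(z,y)}\Big),$$
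$$\zeta=\Theta_c(z,\cdot),\qquad\zeta'=\frac{G'-c}{G'+c}.$$
Then $\zeta(x)$ is close to $\zeta'(y)$ for most fast pairs $(x,y)$.

\emph{The function $\chi$.} Since $\Im\lambda$ is bounded, $\lambda_s-\bE'_r\lambda_s$ is bounded in $L^2(\bP'_r)$ for each $s$. For most $x$ we have $\ell_t\ge2L$. So there is a rational $s<t$ with $\lambda_t-\lambda_s=L+O(1)$ in $\bP'_r$-probability.

Choose an entire function $\varphi$, depending only on $n$, with $|\varphi(u)-u^n|\le1/n$ on $[0,1]$ and $(1+|u|)|\varphi(u)|\le4$ on a strip around the real axis. Put
$$\chi(y)=\varphi\Big(\frac{\lambda'_t-\lambda'_s}L\Big)\,\frac{\Psi_t-\Psi_s}L .$$
By \eqref{cl2}, $|\chi|\le C$ for all $y$. Moreover $\chi$ is $A$-valued. Condition it on finite $\sigma$-algebras of $\Omega$. This shows that, for almost every $z$, it is a limit of a bounded sequence in $A$, almost everywhere for the measure $\int\bar\nu_x\,d\bP'$. We replace $\chi$ by a close approximant from $A$.

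By \eqref{lin}, $\chi(y)$ is close to $\rho^np$ for most pairs. Therefore $P\chi$ is close to $f$ for most $x$, and $\chi$ is small at most pairs which are not fast.

\emph{Conclusion.} The conditions used above are $\cF'_r$-measurable in $x$ and hold on a set of positive measure. By Fubini's theorem we may fix $z,z',c,d,r,s,t$ so that they hold on a set $E\in\cF'_r$ of positive measure. Shrink $E$ until $\Gamma$, $\bE'_r\zeta$ and the conditional expectation in \eqref{cell} are almost constant on it, and use a constant value of $\Gamma$ in $\zeta'$. Put $m=\bP'(\,\cdot\,|E)$, and rename $1_Eh^c/c$ as $h$. Then $h\in A$ and $hm\in A^\perp$.

Now let $N\to\infty$ slowly. Property 2 of Theorem~\ref{inner} has been shown, and \eqref{cell} becomes
\begin{equation}\label{last}
\lim\Big|\int\zeta^kh\,P\chi\,dm\Big|\ge\eta_0/2 .
\end{equation}
By Lemma~\ref{herg}, $\zeta$ is approximated in $L^1(m)$ by a bounded sequence in $A$. Hence $\|[\zeta^jhm]\|\to0$ for $j\ge0$, and \eqref{last} forces $k<0$. For the same reason, the law of $\zeta$ tends to the harmonic measure of a point of the closed disc. By \eqref{last}, $\zeta$ is not asymptotically constant, so this point lies in the open disc. Replacing $\zeta$ and $\zeta'$ by their $|k|$-th powers completes the proof. \qed

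\begin{thebibliography}{99}
\bibitem{ac} A.~Acuaviva, Preservation of primariness under $\ell_1$-, $c_0$-, and $\ell_\infty$-sums of Banach spaces, arXiv:2606.26417.
\bibitem{b1} J.~Bourgain, On the primarity of $H^\infty$-spaces, Israel J. Math. 45 (1983), 329--336.
\bibitem{b2} J.~Bourgain, New Banach space properties of the disc algebra and $H^\infty$, Acta Math. 152 (1984), 1--48.
\bibitem{gw} A.~M.~Gleason and H.~Whitney, The extension of linear functionals defined on $H^\infty$, Pacific J. Math. 12 (1962), 163--182.
\bibitem{hmp} B.~Host, J.-F.~M\'ela and F.~Parreau, Analyse harmonique des mesures, Ast\'erisque 135--136 (1986).
\bibitem{ik} M.~Izumisawa and N.~Kazamaki, Weighted norm inequalities for martingales, T\^ohoku Math. J. 29 (1977), 115--124.
\bibitem{ki} S.~V.~Kislyakov, Interpolation of $H^p$-spaces: some recent developments, Israel Math. Conf. Proc. 13 (1999), 102--140.
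\bibitem{lmms} R.~Lechner, P.~Motakis, P.~F.~X.~M\"uller and Th.~Schlumprecht, The space $L_1(L_p)$ is primary for $1<p<\infty$, arXiv:2102.10088.
\bibitem{li} J.~Lindenstrauss, On complemented subspaces of $m$, Israel J. Math. 5 (1967), 153--156.
\bibitem{lu} W.~Lusky, On the isomorphism classes of weighted spaces of harmonic and holomorphic functions, Studia Math. 175 (2006), 19--45.
\bibitem{mu1} P.~F.~X.~M\"uller, Two remarks on primary spaces, Math. Proc. Cambridge Philos. Soc. 153 (2012); arXiv:0911.0074.
\bibitem{mu2} P.~F.~X.~M\"uller, Hardy Martingales, Cambridge University Press, 2022.
\bibitem{ro} H.~P.~Rosenthal, On relatively disjoint families of measures, with some applications to Banach space theory, Studia Math. 37 (1970), 13--36.
\bibitem{va} N.~Th.~Varopoulos, The Helson--Szeg\H o theorem and $A_p$-functions for Brownian motion and several variables, J. Funct. Anal. 39 (1980), 85--121.
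\bibitem{wa} H.~M.~Wark, The $\ell^\infty$ direct sum of $L^p$ $(1<p<\infty)$ is primary, J. London Math. Soc. 75 (2007), 176--186.
\bibitem{wo} P.~Wojtaszczyk, On projections in spaces of bounded analytic functions with applications, Studia Math. 65 (1979), 147--173.
\end{thebibliography}

\end{document}
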